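\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\def\bA{{\mathbb A}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cI{{\mathcal I}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\def\supp{\operatorname{supp}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title[Dynamical degrees of polynomial maps]{The first dynamical degree of a polynomial map is an algebraic integer}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, in characteristic zero, the first dynamical degree of a dominant polynomial self-map of $\bA^d$, $d\ge 2$, is an algebraic integer of degree at most $d$, and at most $d-1$ for automorphisms, as conjectured by Dang and Favre.
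\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

The growth of degrees under iteration is a basic measure of the complexity of a rational self-map $f$ of $\bP^d$. Its exponential rate
$$
\lambda_1(f):=\lim_{n\to\infty}\deg(f^n)^{1/n}
$$
is the {\em first dynamical degree}. Bellon and Viallet conjectured that this number is always an algebraic integer \cite{BV}. This turned out to be false. There are rational self-maps of $\bP^2$ \cite{BDJ}, and birational self-maps of $\bP^d$ for $d\ge 3$ \cite{BDJK}, with transcendental $\lambda_1$.

For {\em polynomial} maps the evidence has pointed the other way. The first dynamical degree of an automorphism of $\bA^2$ is an integer, by Friedland--Milnor \cite{FM}. For a dominant endomorphism of $\bA^2$ it is an integer or a quadratic integer, by Favre--Jonsson \cite{FJ}, who found a fixed point of the induced map on the tree of valuations at infinity. In higher dimensions, the expected answer was formulated by Dang and Favre, see \cite{DF} and \cite[Section 1]{BvS}.

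\

\noindent
{\bf Conjecture:} For a dominant polynomial self-map $f$ of $\bA^d$, $d\ge 2$, the number $\lambda_1(f)$ is an algebraic integer of degree $\le d$. If $f$ is an automorphism, the degree is $\le d-1$.

\

The general results known so far require the inequality
$$
\lambda_1(f)^2>\lambda_2(f)
$$
between the first two dynamical degrees, which provides a spectral gap. Under this assumption, Dang and Favre showed that $\lambda_1(f)$ is an algebraic number of degree $\le d$. They deduced that dynamical degrees of automorphisms of $\bA^3$ are algebraic of degree $\le 6$ \cite{DF}. Under the same assumption, integrality has recently been established for automorphisms of affine varieties; see the account in \cite[Section 1]{Kuz}, where it is asked whether a regularizable birational map can have transcendental $\lambda_1$. Explicit computations are available for special classes of maps, e.g., affine-triangular automorphisms of $\bA^3$ \cite{BvS}.

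\

Throughout, the ground field $k$ has characteristic zero. Degrees do not change under field extensions, so we take $k$ algebraically closed. We prove the conjecture, with no hypothesis on $\lambda_2(f)$. In detail, let $f$ be a dominant polynomial self-map of $\bA^d$, $d\ge 2$.
\begin{itemize}
\item The number $\lambda_1(f)$ is an algebraic integer of degree $\le d$. The same holds for dominant endomorphisms of any weighted affine cone of dimension $d$ (Theorem~\ref{thm:main}).
\item If the Jacobian of $f$ is constant, then the degree is $\le d-1$ (Theorem~\ref{thm:aut}). In particular, all dynamical degrees of automorphisms of $\bA^3$ are integers or quadratic integers.
\item For fixed $d$ and bounded $\deg(f)$, only finitely many values of $\lambda_1(f)$ occur (Corollary~\ref{coro:finite}).
\item There is always an eigenvaluation at infinity with eigenvalue $\lambda_1(f)$ (Corollary~\ref{coro:eigen}).
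\end{itemize}
Both degree bounds are sharp. We do not treat arbitrary affine varieties, so the question in \cite{Kuz} remains open in that generality.

The proof is topological. The map $f$ induces a self-map of the cone over the dual complex at infinity of any normal crossings compactification. We single out a contractible open subset of this complex, consisting of valuations with maximal growth. The Lefschetz fixed point theorem then gives an eigenvector in its closure. The eigenvalue is an algebraic integer $\ge \lambda_1(f)$, and it equals $\lambda_1(f)$ once the compactification is blown up sufficiently.

The strategy of looking for an eigenvaluation is due to Favre and Jonsson \cite{FJ}. Our growth function is a variant of the nef eigenclasses of \cite{BFJ-growth} and \cite{DF}, and the contraction follows Berkovich's use of group actions \cite[Chapter 6]{Ber}.

The paper is organized as follows. Section~\ref{sect:gen} collects standard facts about valuations and dual complexes. In Section~\ref{sect:growth} we construct the growth function and show that its positivity locus is contractible. Section~\ref{sect:eigen} contains the fixed point argument. We apply it to endomorphisms in Section~\ref{sect:endo} and to automorphisms in Section~\ref{sect:aut}.

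\section{Generalities}
\label{sect:gen}

\subsection{Degrees}

Let
$$
R=\bigoplus_{j\ge 0}R_j,\qquad R_0=k,
$$
be a finitely generated graded domain of dimension $d\ge 1$, with fraction field $K$, and put $U=\Spec(R)$. Fix nonzero homogeneous generators $x_1,\ldots,x_m$, of degrees $e_1,\ldots,e_m>0$. For $0\neq P\in R$, let $\deg(P)$ be the largest degree of a nonzero homogeneous component of $P$. The main case is $U=\bA^d$, with $m=d$ and all $e_i=1$.

Let $f\colon U\to U$ be a dominant morphism; it need not respect the grading. Put
$$
D_n=\deg(f^n):=\max_i\,\deg(f^{n*}x_i)/e_i .
$$
We have $D_{n+l}\le D_nD_l$, and the $D_n$ are bounded away from zero. Thus
$$
\lambda=\lambda_1(f):=\lim_{n\to\infty} D_n^{1/n}
$$
exists, and
\begin{equation}
\label{eqn:fekete}
D_n\ge\lambda^n\ge 1 .
\end{equation}

A {\em degree function} is a map $\delta=-v$, where $v\colon K^\times\to\bR$ is a valuation trivial on $k$. We put $\delta(0)=-\infty$. For example, $\deg$ extends to a degree function. Let $\cV$ be the set of all degree functions, with the topology of pointwise convergence on $K^\times$. We write
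$$
\delta\le\delta'\quad\text{ if }\quad \delta(P)\le\delta'(P)\text{ for all }P\in R .
$$
The map
$$
f_*\colon\cV\to\cV,\qquad f_*\delta:=\delta\circ f^*,
$$
is continuous. It is {\em homogeneous}, i.e., it commutes with multiplication by nonnegative real numbers. Since $f^*R\subseteq R$, it also preserves the order.

For $t\in\bR\cup\{-\infty\}$ put $t^+:=\max(t,0)$, and let
$$
\|\delta\|:=\max_i\,\delta(x_i)^+/e_i .
$$
Then $\delta(P)\le\|\delta\|\deg(P)$ for $0\ne P\in R$. Consequently,
\begin{equation}
\label{eqn:bound}
\|f^n_*\delta\|\le D_n\|\delta\|,\qquad \|f^n_*\deg\|=D_n .
\end{equation}

\subsection{Models}

A {\em model} consists of a smooth projective variety $X$, a simple normal crossings divisor $E=\sum_{i\in I}E_i$, and a proper birational morphism $X\setminus E\to U$. We require that all nonempty intersections
$$
E_J:=\bigcap_{i\in J}E_i,\qquad J\subseteq I,
$$
be irreducible. When $U=\bA^d$, we also require $X\setminus E=U$.

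A model is {\em adapted} to a finite set $\cQ\subset R\setminus\{0\}$ if every $Q\in\cQ$ extends to a morphism $X\to\bP^1$. Adapted models exist for every $\cQ$, by Hironaka's theorem. The cone complex and the dual complex of a model are
$$
S:=\{a\in\bR_{\ge0}^I \mid E_{\supp(a)}\ne\emptyset\},\qquad
\Delta:=\{a\in S\mid |a|=1\},
$$
where $|a|=\sum_i|a_i|$. A point of $S$ has at most $d$ nonzero coordinates.

We will use the following standard constructions, see \cite[Sections 3 and 4]{JM}.

\begin{itemize}
\item {\bf (Mon):}
Let $a\in S$. Choose a closed point $p\in E_{\supp(a)}$ and local coordinates at $p$ that include equations of all $E_i$ through $p$. Give weight $a_i$ to the equation of $E_i$, and weight $0$ to the other coordinates. For $0\ne g\in\cO_{X,p}$, let $v_a(g)$ be the least weight of a monomial in the Taylor series of $g$. This defines a valuation of $K$, independent of the choices, with value group $\sum_i\bZ a_i$. The map
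$$
S\to\cV,\qquad a\mapsto\delta_a:=-v_a,
$$
is continuous and homogeneous. A nonzero $P\in R$ has poles only along $E$. Hence, on each cone of $S$, the function $a\mapsto\delta_a(P)$ is a maximum of linear forms, and so is convex.

\item {\bf (Ret):}
For $\delta=-v\in\cV$ and a divisor $D$ on $X$, let $v(D)$ be the value of $v$ on a local equation of $D$ at the center of $v$. Put
$$
\rho\colon\cV\to S,\qquad \rho(\delta):=(v(E_i))_{i\in I}.
$$
This map is homogeneous, $\rho(\delta_a)=a$, and the coordinates of $\rho(\delta)$ lie in $\delta(K^\times)$. It is continuous: if $\cO_X(D)\subset K$ is generated by global sections $g_j$, then $v(D)=\max_j\delta(g_j)$, and every divisor is a difference of two such divisors. Finally,
\begin{equation}
\label{eqn:ret}
\delta\le\delta_{\rho(\delta)} .
\end{equation}
Indeed, let $a=\rho(\delta)$. In the local ring at the center of $v$, the ideals $\{v_a\ge c\}$ are generated by monomials in the equations of the $E_i$. So $v\ge v_a$ on this ring, with equality on such monomials.

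\item {\bf (Pol):}
If $0\neq Q\in R$ extends to a morphism $X\to\bP^1$, then $\delta(Q)^+$ is the value of $v=-\delta$ on the polar divisor of $Q$. This divisor is supported on $E$, so
$$
\delta(Q)^+=\delta_{\rho(\delta)}(Q)^+\qquad\text{for all }\delta\in\cV .
$$
\end{itemize}

If $\|\delta\|=0$, then $-\delta$ has a center on $U$, hence on $X\setminus E$, and $\rho(\delta)=0$. Therefore
\begin{equation}
\label{eqn:pos}
\|\delta_a\|>0\qquad\text{for all }a\in\Delta .
\end{equation}

\section{Valuations of maximal growth}
\label{sect:growth}

\subsection{The growth function}

\begin{prop}
\label{prop:theta}
There is a homogeneous, order-preserving function $\theta\colon\cV\to\bR_{\ge0}$ such that
$$
\theta(\delta)\le\|\delta\|,\qquad\theta(\deg)=1,\qquad\theta(f_*\delta)=\lambda\,\theta(\delta),
$$
and such that, for every model, $a\mapsto\theta(\delta_a)$ is convex on each cone of $S$.
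\end{prop}

\begin{proof}
For $0<z<1/\lambda$, put
$$
D(z):=\sum_{n\ge0}D_nz^n,\qquad
\theta_z(\delta):=\frac1{D(z)}\sum_{n\ge0}\|f^n_*\delta\|\,z^n .
$$
The function $\theta_z$ is homogeneous and order-preserving, and it is convex on cones by {\bf (Mon)}. By \eqref{eqn:bound}, we have $0\le\theta_z(\delta)\le\|\delta\|$ and $\theta_z(\deg)=1$. Moreover,
$$
z\,\theta_z(f_*\delta)=\theta_z(\delta)-\frac{\|\delta\|}{D(z)} .
$$
By \eqref{eqn:fekete}, $D(z)\to\infty$ as $z\to1/\lambda$. Let $\theta$ be a cluster point of the $\theta_z$, as $z\to1/\lambda$, in the compact space $\prod_{\delta\in\cV}[0,\|\delta\|]$. It has all the required properties.
\end{proof}

We fix such a function $\theta$. Given a model, we write $\theta(a):=\theta(\delta_a)$ for $a\in S$. By \eqref{eqn:ret},
\begin{equation}
\label{eqn:increase}
\theta(\rho(\delta))\ge\theta(\delta)\qquad\text{for all }\delta\in\cV .
\end{equation}

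\subsection{Continuity}

The next estimate is a weak form of the Lipschitz bound of Boucksom--Favre--Jonsson \cite{BFJ-izumi}. We include a proof.

\begin{lemm}
\label{lemm:izumi}
Fix a model and $0\neq a\in S$. There is a constant $C$ such that
$$
\delta_b(P)\ge\delta_a(P)-C\,|b-a|\deg(P)
$$
for all $0\ne P\in R$ and all $b\in S$ with $\supp(b)\supseteq\supp(a)$.
\end{lemm}

\begin{proof}
We may assume that $N:=\deg(P)\ge1$. Implied constants below depend only on the model and on $a$. The pole order of $P$ along each $E_i$ is $O(N)$. So there is a fixed effective divisor $H=\sum_i h_iE_i$ such that $P$ defines a section $g$ of $\cO_X(NH)$. Evaluating $v_b$ on $g$ in a local trivialization, we have
$$
\delta_b(P)=N\sum_ih_ib_i-v_b(g).
$$
It suffices to prove that $v_b(g)\le v_a(g)+O(N)\,|b-a|$.

Fix a projective embedding of $X$. On a smooth subvariety, the multiplicity of an effective divisor at a point is at most its degree. In particular, $g$ has multiplicity $O(N)$ at every point, and so $c:=v_a(g)=O(N)$.

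Let $J=\supp(a)$. The ideal sheaves $\cI_c=\{v_a\ge c\}$ and $\cI_{>c}=\{v_a>c\}$ are locally generated by monomials in the equations of the $E_j$, $j\in J$, and
$$
\cI_c/\cI_{>c}=\bigoplus_{\alpha}\cO_{E_J}\Big(-\sum_{j\in J}\alpha_jE_j\Big),
$$
where $\alpha\in\bZ_{\ge0}^J$ runs over the solutions of $\sum_ja_j\alpha_j=c$. Thus, for one such $\alpha$, the section $g$ induces a nonzero section
$$
g_\alpha\in \mathrm H^0\Big(E_J,\cO_{E_J}\Big(NH-\sum_{j\in J}\alpha_jE_j\Big)\Big).
$$
Since $a_j>0$ for $j\in J$, we have $|\alpha|=O(N)$. Hence $g_\alpha$ has multiplicity $O(N)$ at every point of $E_J$.

Choose a closed point $p\in E_{\supp(b)}\subseteq E_J$ and coordinates as in {\bf (Mon)}. By the above, the Taylor series of $g$ at $p$ contains a monomial of total degree $O(N)$ whose exponents in the equations of the $E_j$, $j\in J$, are the $\alpha_j$. Its weight for $a$ is $c$. Its weight for $b$ is therefore at most $c+O(N)\,|b-a|$.
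\end{proof}

\begin{coro}
\label{coro:cont}
For every model, the function $\theta\colon S\to\bR_{\ge0}$ is continuous.
\end{coro}

\begin{proof}
Continuity at $0$ follows from $0\le\theta(b)\le\|\delta_b\|$. Let $a\ne0$, and let $b\in S$ tend to $a$, so that eventually $\supp(b)\supseteq\supp(a)$. Lemma~\ref{lemm:izumi}, applied to the functions $f^{n*}x_i$, gives
$$
\|f^n_*\delta_b\|\ge\|f^n_*\delta_a\|-C\,|b-a|\,D_n\qquad\text{for all }n .
$$
Hence $\theta(b)\ge\theta(a)-C|b-a|$.

For the opposite inequality, fix $0<\epsilon<1$. For $b$ close to $a$, the vector $b':=b-(1-\epsilon)a$ lies in the smallest cone containing $b$. Convexity and homogeneity give
$$
\theta(b)\le(1-\epsilon)\theta(a)+\|\delta_{b'}\| .
$$
Since $b'\to\epsilon a$, we obtain $\limsup\theta(b)\le\theta(a)+\epsilon\|\delta_a\|$, and $\epsilon$ was arbitrary.
\end{proof}

\subsection{Contractibility}

This is the step that relies on the grading of $R$.

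\begin{prop}
\label{prop:contr}
For every model, the open set
$$
\Omega:=\{a\in\Delta\mid\theta(a)>0\}
$$
is nonempty and contractible.
\end{prop}

\begin{proof}
Scaling by $1+y$ defines an injective ring homomorphism
$$
R\to R[y],\qquad P=\sum_jP_j\ \mapsto\ \sum_j(1+y)^jP_j=:\sum_{l=0}^{\deg(P)}P^{[l]}y^l,
$$
where $P_j\in R_j$. Here $P^{[0]}=P$, and the last coefficient is the top homogeneous component of $P$. For $\delta\in\cV$ and $t\in\bR$, put
$$
\delta^t(P):=\max_l\big(\delta(P^{[l]})+lt\big).
$$
By Gauss's lemma, $\delta^t$ extends to a degree function. Clearly, $\delta^t\ge\delta$. Define
$$
G\colon\cV\times[-\infty,+\infty]\to\cV,\qquad
G(\delta,t):=\begin{cases}
\delta,&t=-\infty,\\
\delta^t/\max(1,t),&t\in\bR,\\
\deg,&t=+\infty.
\end{cases}
$$
This map is continuous. Indeed, fix $P\ne0$. The finitely many functions $\delta\mapsto\delta(P^{[l]})$ with $P^{[l]}\ne0$ are real-valued and continuous. Locally uniformly in $\delta$, the maximum is therefore attained at $l=0$ for $t\ll0$, and at $l=\deg(P)$ for $t\gg0$.

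If $\theta(\delta)>0$, then $\theta(G(\delta,t))>0$ for all $t$. For finite $t$ this follows from $\delta^t\ge\delta$, and for $t=+\infty$ from $\theta(\deg)=1$. By \eqref{eqn:increase}, the formula
$$
(a,t)\mapsto\frac{\rho(G(\delta_a,t))}{|\rho(G(\delta_a,t))|}
$$
defines a continuous map $\Omega\times[-\infty,+\infty]\to\Omega$. It is the identity for $t=-\infty$. For $t=+\infty$ it is the constant map to the point $\rho(\deg)/|\rho(\deg)|$, which lies in $\Omega$ by \eqref{eqn:increase}.
\end{proof}

\section{Eigenvectors on cone complexes}
\label{sect:eigen}

The following statement is purely topological. It is an analog of the Perron--Frobenius theorem for a union of cones.

\begin{prop}
\label{prop:eigen}
Let $I$ be a finite set, $\Delta$ a subcomplex of the standard simplex in $\bR^I$, and $S$ the cone over $\Delta$. Let
$$
T\colon S\to S,\qquad\theta\colon S\to\bR_{\ge0}
$$
be continuous homogeneous maps, and let $\lambda>0$. Assume that
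\begin{enumerate}
\item $\theta$ is convex on each cone of $S$,
\item $\theta(Ta)\ge\lambda\,\theta(a)$ for all $a\in S$,
\item $\Omega=\{a\in\Delta\mid\theta(a)>0\}$ is nonempty and contractible.
\end{enumerate}
Then $Ta=\mu a$ for some $a\in\Delta$ and some $\mu\ge\lambda$.
\end{prop}

\begin{proof}
By (2), $T$ does not vanish on $\Omega$ and induces a continuous map
$$
\bar T\colon\Omega\to\Omega,\qquad\bar Ta:=Ta/|Ta| .
$$
With $M:=\max_{a\in\Delta}|Ta|$, we have
\begin{equation}
\label{eqn:Tbar}
\theta(\bar Ta)\ge\frac{\lambda}{|Ta|}\,\theta(a)\ge\frac\lambda M\,\theta(a).
\end{equation}
Fix $C>0$ with $(1+C)\lambda/M\ge2$, and let $\epsilon>0$.

\

\noindent
{\bf Step 1.} {\em A small perturbation pushes points away from the zeros of $\theta$.}
Each point $p$ of the compact set $\Delta\setminus\Omega$ has the open neighborhood
$$
W_p:=\{a\in\Delta\mid |a-p|<\epsilon,\ \ (1+C)a_i>Cp_i\text{ for all }i\in\supp(p)\}.
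$$
Cover $\Delta\setminus\Omega$ by finitely many of these, $W_{p^1},\ldots,W_{p^r}$. Let $\psi_0,\psi_1,\ldots,\psi_r$ be a partition of unity on $\Delta$ subordinate to the cover $\Omega,W_{p^1},\ldots,W_{p^r}$. Put
$$
h(a):=\psi_0(a)\,a+\sum_{j=1}^r\psi_j(a)\big((1+C)a-Cp^j\big).
$$
If $\psi_j(a)>0$ and $j\ge1$, then both $p^j$ and $(1+C)a-Cp^j$ lie in the smallest closed simplex containing $a$. So $h(a)$ lies in that simplex, and $h\colon\Delta\to\Delta$ is a continuous map with
\begin{equation}
\label{eqn:close}
|h(a)-a|\le C\epsilon .
\end{equation}
We have
$$
\big(1+C(1-\psi_0(a))\big)\,a=h(a)+C\sum_{j=1}^r\psi_j(a)\,p^j .
$$
Since $\theta$ is subadditive on each cone and $\theta(p^j)=0$, it follows that
\begin{equation}
\label{eqn:push}
\theta(h(a))\ge\big(1+C(1-\psi_0(a))\big)\,\theta(a)\ge\theta(a).
\end{equation}

\

\noindent
{\bf Step 2.} {\em The map $g:=h\circ\bar T\colon\Omega\to\Omega$ has a fixed point.}
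Choose $\eta>0$ such that $\theta\ge\eta$ on the support of $\psi_0$. Then
\begin{equation}
\label{eqn:trap}
\theta(g(a))\ge\min\big(\eta,\,2\theta(a)\big)\qquad\text{for all }a\in\Omega .
\end{equation}
Indeed, if $\theta(\bar Ta)\ge\eta$, this follows from \eqref{eqn:push}. Otherwise $\psi_0(\bar Ta)=0$, and \eqref{eqn:push} and \eqref{eqn:Tbar} give $\theta(g(a))\ge2\theta(a)$.

Put $A:=\{a\in\Delta\mid\theta(a)\ge\eta\}$. By \eqref{eqn:trap}, every compact subset of $\Omega$ is mapped into $A$ by all sufficiently high iterates of $g$. In particular, $A\ne\emptyset$. Take a subdivision of $\Delta$ so fine that $\theta$ varies by at most $\eta/2$ on each simplex. Let $\Pi$ be the union of its closed simplices that meet $A$. This is a finite polyhedron on which $\theta\ge\eta/2$. By \eqref{eqn:trap},
$$
g(\Pi)\subseteq A\subseteq\Pi .
$$

By (3), the inclusion $\Pi\to\Omega$ is homotopic to a constant map. The image of the homotopy is compact, so some iterate $g^n$ maps it into $\Pi$. Thus $g^n\colon\Pi\to\Pi$ is homotopic to a constant map within $\Pi$. It follows that $g$ acts nilpotently on the reduced rational homology of $\Pi$, and the Lefschetz number of $g|_\Pi$ is $1$. By the Lefschetz fixed point theorem, $g$ has a fixed point $a^\epsilon\in\Pi$.

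\

\noindent
{\bf Step 3.} {\em Passage to the limit.}
By \eqref{eqn:push} and \eqref{eqn:Tbar},
$$
\theta(a^\epsilon)=\theta(h(\bar Ta^\epsilon))\ge\frac{\lambda}{|Ta^\epsilon|}\,\theta(a^\epsilon).
$$
As $\theta(a^\epsilon)>0$, we get $|Ta^\epsilon|\ge\lambda$. By \eqref{eqn:close},
$$
\big|\,Ta^\epsilon-|Ta^\epsilon|\,a^\epsilon\big|\le MC\epsilon .
$$
The constants $M$ and $C$ do not depend on $\epsilon$. Any accumulation point $a\in\Delta$ of the $a^\epsilon$, as $\epsilon\to0$, satisfies $Ta=\mu a$ with $\mu=|Ta|\ge\lambda$.
\end{proof}

\begin{exam}
\label{exam:torus}
Assumption (3) cannot be dropped. Let $S$ be a complete simplicial fan in $\bR^2=\mathbb C$, let $T$ be multiplication by $1+2\sqrt{-1}$, and let $\theta$ be the absolute value. Then (1) and (2) hold with $\lambda=\sqrt5$, but $\Omega$ is a circle and there is no invariant ray. This situation arises for the corresponding monomial endomorphism of the torus $\bG_m^2$.
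\end{exam}

\section{Endomorphisms}
\label{sect:endo}

We return to the setting of Section~\ref{sect:gen}.

\begin{theo}
\label{thm:main}
For every dominant morphism $f\colon U\to U$, and in particular for every dominant polynomial self-map of $\bA^d$, the number $\lambda_1(f)$ is an algebraic integer of degree at most $d$.
\end{theo}

The proof rests on the following proposition, which realizes $\lambda=\lambda_1(f)$ as an eigenvalue on a single model. Put
$$
\cQ_n:=\{f^{j*}x_i\mid 1\le i\le m,\ 0\le j\le n\}.
$$

\begin{prop}
\label{prop:exact}
There is an integer $n$ such that, on every model adapted to $\cQ_n$, some $a\in\Delta$ satisfies
$$
\rho(f_*\delta_a)=\lambda a .
$$
\end{prop}

\begin{proof}
Any $d+1$ elements of $K$ are algebraically dependent. For each $i$, fix a nonzero polynomial $F_i\in k[y_0,\ldots,y_d]$ with
\begin{equation}
\label{eqn:relation}
F_i(x_i,f^*x_i,\ldots,f^{d*}x_i)=0 .
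\end{equation}
Let $\Lambda$ be the set of real roots of the polynomials
\begin{equation}
\label{eqn:polys}
\sum_{j=0}^d(\alpha_j-\beta_j)\,t^j,
\end{equation}
where $y^\alpha$ and $y^\beta$ are distinct monomials occurring in the same $F_i$. This is a finite set, independent of any model. Since $D_n^{1/n}\to\lambda$, we can choose $n\ge d$ such that
\begin{equation}
\label{eqn:gap}
\Lambda\cap\big(\lambda,D_n^{1/n}\big]=\emptyset .
\end{equation}

Take a model adapted to $\cQ_n$, and consider the continuous homogeneous map
$$
T\colon S\to S,\qquad Ta:=\rho(f_*\delta_a).
$$
By \eqref{eqn:increase} and Proposition~\ref{prop:theta},
$$
\theta(Ta)\ge\theta(f_*\delta_a)=\lambda\,\theta(a).
$$
The remaining assumptions of Proposition~\ref{prop:eigen} hold by Proposition~\ref{prop:theta}, Corollary~\ref{coro:cont}, and Proposition~\ref{prop:contr}. We obtain $a\in\Delta$ and $\mu\ge\lambda$ with $Ta=\mu a$. It remains to show that $\mu=\lambda$.

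Applying {\bf (Pol)} to $f_*\delta_a$ gives
\begin{equation}
\label{eqn:step}
\delta_a(f^*Q)^+=\delta_{Ta}(Q)^+=\mu\,\delta_a(Q)^+
\end{equation}
for all $Q\in\cQ_n$. By induction on $j$,
\begin{equation}
\label{eqn:geom}
\delta_a(f^{j*}x_i)^+=\mu^j\,\delta_a(x_i)^+,\qquad 0\le j\le n .
\end{equation}
Together with \eqref{eqn:bound}, this yields
$$
\mu^n\|\delta_a\|=\|f^n_*\delta_a\|\le D_n\|\delta_a\| .
$$
By \eqref{eqn:pos}, $\|\delta_a\|>0$. Hence $\mu\le D_n^{1/n}$.

Now choose $i$ with $c:=\delta_a(x_i)>0$. By \eqref{eqn:geom}, we have $\delta_a(f^{j*}x_i)=c\mu^j$ for $0\le j\le d$. So $\delta_a$ takes the value $c\sum_j\alpha_j\mu^j$ on the term of \eqref{eqn:relation} coming from a monomial $y^\alpha$. The sum of these terms is zero, so the maximal value is attained at least twice. Thus $\mu\in\Lambda$, and $\mu=\lambda$ by \eqref{eqn:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
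Take $a$ as in Proposition~\ref{prop:exact}. By {\bf (Mon)},
$$
\Gamma:=\delta_a(K^\times)=\sum_i\bZ a_i
$$
is a nonzero free abelian group of rank at most $d$. By {\bf (Ret)}, the coordinates $\lambda a_i$ of $\rho(f_*\delta_a)$ lie in $\delta_a(f^*K^\times)\subseteq\Gamma$. Therefore
\begin{equation}
\label{eqn:lattice}
\lambda\Gamma\subseteq\Gamma .
\end{equation}
So $\lambda$ is a root of the characteristic polynomial of an endomorphism of $\Gamma$. This polynomial is monic, with integer coefficients, and has degree at most $d$.
\end{proof}

We record two further consequences.

\begin{coro}
\label{coro:finite}
For given $d$ and $D$, the first dynamical degrees of dominant polynomial self-maps of $\bA^d$ of degree $\le D$ form a finite set.
\end{coro}

\begin{proof}
The arguments of $F_i$ in \eqref{eqn:relation} have degree $\le D^d$. Choose $N=N(d,D)$ with
$$
\binom{N+d+1}{d+1}>\binom{ND^d+d}{d}.
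$$
By linear algebra, we can take all $F_i$ of degree $\le N$. We have seen that $\lambda\in\Lambda$. So $\lambda$ is a root of a nonzero polynomial \eqref{eqn:polys} of degree $\le d$, whose coefficients are integers of absolute value $\le N$.
\end{proof}

As in \cite{FJ}, an eigenvaluation is allowed to take infinite values on nonzero elements.

\begin{coro}
\label{coro:eigen}
There is a function $\delta\colon R\to\bR\cup\{-\infty\}$, vanishing on $k^\times$, with $\|\delta\|=1$, such that, for all $P,Q\in R$,
$$
\delta(PQ)=\delta(P)+\delta(Q),\qquad\delta(P+Q)\le\max(\delta(P),\delta(Q)),
$$
and
$$
\delta(f^*P)=\lambda_1(f)\,\delta(P).
$$
\end{coro}

\begin{proof}
Let $n$ be as in Proposition~\ref{prop:exact}, and let $\cQ\supseteq\cQ_n$ be a finite subset of $R\setminus\{0\}$. Apply the proposition to a model adapted to $\cQ$, and rescale. As in \eqref{eqn:step}, we obtain $\delta_\cQ\in\cV$ with $\|\delta_\cQ\|=1$ and
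$$
\delta_\cQ(f^*Q)^+=\lambda\,\delta_\cQ(Q)^+\qquad\text{for all }Q\in\cQ .
$$
Let $\delta$ be a cluster point of the net $(\delta_\cQ)$ in the compact space $\prod_{P\ne0}[-\infty,\deg(P)]$, and put $\delta(0)=-\infty$. All properties except the last pass to the limit, and we have $\delta(f^*Q)^+=\lambda\,\delta(Q)^+$ for every $Q\in R$.

Choose $i$ with $c:=\delta(x_i)>0$, so that $\delta(f^*x_i)=\lambda c$. Taking $Q=Px_i^l$ gives
$$
\big(\delta(f^*P)+l\lambda c\big)^+=\big(\lambda\,\delta(P)+l\lambda c\big)^+\qquad\text{for all }l\ge0 .
$$
Letting $l\to\infty$ proves the last property.
\end{proof}

\section{Automorphisms}
\label{sect:aut}

\begin{theo}
\label{thm:aut}
Let $d\ge2$, and let $f$ be a polynomial self-map of $\bA^d$ whose Jacobian determinant is a nonzero constant, e.g., an automorphism. Then $\lambda_1(f)$ is an algebraic integer of degree at most $d-1$.
\end{theo}

\begin{proof}
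By Theorem~\ref{thm:main}, we only need to exclude that $\lambda$ has degree $d$. Assume that it does; in particular, $\lambda\ne1$. Take a model and a point $a$ as in Proposition~\ref{prop:exact}.

By \eqref{eqn:lattice}, $\Gamma\otimes\bQ$ is a vector space over $\bQ(\lambda)$, so $\Gamma$ has rank $d$. Thus $a$ has exactly $d$ nonzero coordinates, say $a_1,\ldots,a_d$, and they are linearly independent over $\bQ$. The divisors $E_1,\ldots,E_d$ meet in a single point $p$. Let $z_1,\ldots,z_d$ be their local equations, and put $v:=v_a$.

The valuation $w:=v\circ f^*$ has center $p$, and $w(z_j)=\lambda a_j$. Distinct monomials in the $z_j$ have distinct values under $w$. Expanding an element of $\cO_{X,p}$ modulo a high power of the maximal ideal, we see that its value is the least value of a monomial in its Taylor series. Hence
\begin{equation}
\label{eqn:true}
v\circ f^*=\lambda v .
\end{equation}

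Write
$$
\omega:=dx_1\wedge\cdots\wedge dx_d=u\,\omega_0,\qquad
\omega_0:=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_d}{z_d},
$$
with $u\in K^\times$. We claim that $v(u)=0$. The residue field of $v$ is $k$, so
$$
f^*z_j=c_j\,z_1^{m_{1j}}\cdots z_d^{m_{dj}}\,(1+g_j),\qquad c_j\in k^\times,\quad v(g_j)>0 .
$$
The integer matrix $(m_{ij})$ represents multiplication by $\lambda$ on $\Gamma$, and thus has nonzero determinant. The derivations $z_i\,\partial/\partial z_i$ do not decrease $v$: this is clear for power series, and follows for fractions from the quotient rule. Therefore
$$
f^*\omega_0=\big(\det(m_{ij})+g\big)\,\omega_0,\qquad v(g)>0 .
$$
Since $f^*\omega$ is a nonzero constant multiple of $\omega$, we find $v(f^*u)=v(u)$. By \eqref{eqn:true}, $(\lambda-1)v(u)=0$, which proves the claim.

The form $\omega$ has no zeros or poles on $X\setminus E=\bA^d$. So $u$ is a unit of $\cO_{X,p}$ times a Laurent monomial in the $z_j$. As $v(u)=0$ and the $a_j$ are linearly independent, $u$ is a unit at $p$.

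On the other hand, $\omega=d(x_1\,dx_2\wedge\cdots\wedge dx_d)$, and all $x_i$ lie in the ring
$$
L:=k[[z_1,\ldots,z_d]]\big[(z_1\cdots z_d)^{-1}\big].
$$
Expanding in the basis $dz_j/z_j$, we get
$$
u=\sum_{j=1}^dz_j\frac{\partial u_j}{\partial z_j},\qquad u_j\in L .
$$
The right side has zero constant term, so $u$ is not a unit at $p$. This is a contradiction.
\end{proof}

For an automorphism $f$ of $\bA^d$, the higher dynamical degrees satisfy $\lambda_{d-1}(f)=\lambda_1(f^{-1})$ and $\lambda_d(f)=1$. So Theorem~\ref{thm:aut} applies to $\lambda_{d-1}(f)$ as well.

\begin{coro}
\label{coro:three}
Every dynamical degree of a polynomial automorphism of $\bA^3$ is an integer or a quadratic integer.
\end{coro}

\begin{exam}
\label{exam:sharp}
The bounds in Theorems~\ref{thm:main} and \ref{thm:aut} are attained. For $d\ge2$, consider the endomorphism
$$
(x_1,\ldots,x_d)\mapsto(x_2,\ldots,x_d,\,x_1x_2),
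$$
and, for $d\ge3$, the automorphism
$$
(x_1,\ldots,x_d)\mapsto(x_2,\ldots,x_d,\,x_1+x_2x_3).
$$
All coefficients are positive, so there are no cancellations under iteration. The degrees of the successive coordinates satisfy
$$
b_{n+d}=b_n+b_{n+1},\qquad\text{respectively,}\qquad b_{n+d}=b_{n+1}+b_{n+2}.
$$
The first dynamical degrees are the positive roots of $t^d-t-1$, respectively, $t^{d-1}-t-1$. These polynomials are irreducible over $\bQ$, by \cite{Sel}.
\end{exam}

\end{document}
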